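\documentclass[reqno]{article}
\usepackage{amssymb,mathtools,amsthm,amsmath}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\lk}{\lambda_{\min}^{(k)}}

\begin{document}

\title{Sharp lower bounds for the Laplacian eigenvalues of token graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a graph on $n$ vertices with algebraic connectivity $\lambda_2(G)$, and let $L_k(G)$ be the Laplacian of its $k$-th token graph, where $k\le n/2$. Lew showed that the eigenvalues of $L_k(G)$ that are not inherited from $L_{k-1}(G)$ are at least $k(\lambda_2(G)-k+1)$, and Alon recently obtained the bound $ck\lambda_2(G)$ for an absolute constant $c>0$.

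We prove that every such eigenvalue $\lambda$ satisfies
\[
\lambda\ge \frac{k\lambda_2(G)}{1+C/\log^2(n/k)},
\]
and that, apart from the value of the absolute constant $C$, this is best possible for all $2\le k\le n/2$. We extend the bound to all irreducible representations of the symmetric group. This proves the comparison conjecture of Hermon and Salez, and hence Oliveira's conjecture on the mixing time of the interchange process. The proofs use a weighted form of Garland's method and a de Finetti-type argument.
\end{abstract}

\section{Introduction}

Let $G$ be a graph on the vertex set $[n]$. Put $k$ identical tokens on distinct vertices, and call two placements adjacent if one is obtained from the other by sliding a token along an edge. The resulting graph on $\binom{[n]}{k}$ is the \emph{$k$-th token graph} of $G$ (see \cite{FM}). We write $L_k(G)$ for its Laplacian, $L(G)$ for the Laplacian of $G$, and $\lambda_2(G)$ for the second smallest eigenvalue of $L(G)$.

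Dalf\'o et al.\ \cite{Dalfo} proved that, for $1\le k\le n/2$, the spectrum of $L_{k-1}(G)$ is a sub-multiset of the spectrum of $L_k(G)$. Following Lew \cite{Lew}, we call the remaining eigenvalues \emph{non-trivial}, and denote the least of them by $\lk(G)$. Using Garland's method \cite{Garland}, Lew showed that the non-trivial eigenvalues are at most $k$ times the largest eigenvalue of $L(G)$, and that
\begin{equation}\label{eq:lew}
\lk(G)\ge k(\lambda_2(G)-k+1).
\end{equation}
The upper bound is attained for all $k\le n/2$ by a perfect matching. The lower bound is attained by some dense graphs, but it says nothing once $k\ge\lambda_2(G)+1$.

For $k$ independent random walks, the analogue of $\lk(G)$ is exactly $k\lambda_2(G)$. Two recent papers come close to this value. Hermon, Kozma and Salez \cite[Corollary 4]{HKS} obtained $\lk(G)\ge(1-o(1))k\lambda_2(G)$ for $k=o(n)$, provided that for each fixed $u>0$ the diagonal entries of $\exp(-uL(G)/\lambda_2(G))$ are $O(1/n)$. This hypothesis fails, for example, for bounded degree expanders and for hypercubes. Alon \cite[Theorem 1.7]{Alon} proved that $\lk(G)\ge ck\lambda_2(G)$ for all graphs, where $c>0$ is an absolute constant.

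Our main result gives the optimal constant $1$ for $k=o(n)$ with no hypothesis on the graph, together with an error term. All logarithms are natural.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every graph $G$ on $n$ vertices and every $1\le k\le n/2$,
\[
\lk(G)\ge\frac{k\lambda_2(G)}{1+C/\log^2(n/k)}.
\]
Moreover, if $n/k\ge C$, then $\lk(G)\ge(1-60/\log^2(n/k))\,k\lambda_2(G)$.
\end{theorem}

The error term has the correct order throughout the range of parameters.

\begin{theorem}\label{thm:sharp}
There is an absolute constant $c>0$ such that, for all $2\le k\le n/2$, some connected simple graph $G$ on $n$ vertices satisfies
\[
\lk(G)\le\left(1-\frac{c}{\log^2(n/k)}\right)k\lambda_2(G).
\]
\end{theorem}

Thus, the minimum of $\lk(G)/(k\lambda_2(G))$ over connected graphs on $n$ vertices is $1-\Theta(1/\log^2(n/k))$, uniformly for $2\le k\le n/2$. We do not determine the best constants. Theorem \ref{thm:main} is stronger than \eqref{eq:lew} whenever $\lambda_2(G)\le(k-1)\log^2(n/k)/C$; when $\lambda_2(G)$ is much larger than this, \eqref{eq:lew} remains the better bound.

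Theorem \ref{thm:main} is a special case of a result on labelled tokens. A \emph{weighted graph} $G$ on $[n]$ is given by weights $w_{xy}=w_{yx}\ge0$ for $x\ne y$. The element
\[
\Delta_G=\sum_{x<y}w_{xy}\bigl(1-(x\,y)\bigr)
\]
of the group algebra of $S_n$ is minus the generator of the \emph{interchange process} on $G$. For a partition $\tau\vdash n$ with first row $\tau_1$, let $\lmin(G,\tau)$ be the least eigenvalue of $\Delta_G$ on the irreducible representation $V_\tau$. Then $\lk(G)=\lmin(G,(n-k,k))$.

\begin{theorem}\label{thm:specht}
There is an absolute constant $C$ such that, for every weighted graph $G$ on $[n]$ and every $\tau\vdash n$ with $k=n-\tau_1\ge1$,
\[
\lmin(G,\tau)\ge\frac{k\lambda_2(G)}{1+C/\log^2(2n/k)}.
\]
\end{theorem}

Alon's bound $ck\lambda_2(G)$ holds in this setting for $k\le n/2$. For $k>n/2$, he derived it from a conjectured comparison between representations \cite{Alon}, which we neither use nor prove. Having the whole range gives the following consequence.

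\begin{corollary}\label{cor:mixing}
There are absolute constants $c,C>0$ such that every connected weighted graph $G$ on $n\ge2$ vertices satisfies
\[
\Delta_G\succeq c\,\frac{\lambda_2(G)}{n}\,\Delta_{K_n}
\]
in every orthogonal representation of $S_n$. In particular, the total variation mixing time of the interchange process on $G$ is at most $C\log n/\lambda_2(G)$.
\end{corollary}

The first assertion was conjectured by Hermon and Salez \cite{HS}, following a weaker comparison of Alon and Kozma \cite{AK}. The second was conjectured by Oliveira \cite{Oliveira}. The bound $O(\log^2n/\lambda_2(G))$ appears in \cite{Alon}.

As in \cite{Lew,Alon}, we freeze all tokens but one, and as in \cite{HKS,Alon}, we replace $G$ by its heat kernel. These steps leave an error term that counts edges between tokens. For small $k/n$ we cancel this term, instead of bounding it, by a choice of weights adapted to the frozen tokens. The weights enter through two standard tools for Schr\"odinger operators, the ground state inequality and IMS localization (see \cite{CFKS}). For $k>n/2$ we condition on the outcome of a measurement, an idea taken from quantum de Finetti theorems (see \cite{BH}). We then apply the spectral gap to a squared Gram matrix, in the spirit of \cite{AKKSTV}.

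Section \ref{sec:prelim} collects the known results that we need. Section \ref{sec:garland} treats small $k/n$. Section \ref{sec:definetti} treats $k>n/2$ and completes the proofs of Theorems \ref{thm:main} and \ref{thm:specht} and of Corollary \ref{cor:mixing}. The graphs of Theorem \ref{thm:sharp} are constructed in Section \ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

For a weighted graph, set $w_{xx}=0$ and $w(x,A)=\sum_{y\in A}w_{xy}$. The degree of $x$ is $w(x,[n])$, and $(L(G)f)(x)=\sum_yw_{xy}(f(x)-f(y))$. The all-ones matrix is denoted by $J$. Our lower bounds are trivial when $\lambda_2(G)=0$, so in proving them we may scale the weights to have $\lambda_2(G)=1$.

On functions on $\binom{[n]}{k}$, the element $\Delta_G$ acts as $L_k(G)$. For $k\le n/2$, the non-trivial eigenvalues are those of the restriction of $L_k(G)$ to the functions $\phi$ satisfying
\begin{equation}\label{eq:balanced}
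\sum_{x\notin A}\phi(A\cup\{x\})=0\qquad\text{for all }A\in\tbinom{[n]}{k-1}
\end{equation}
(see \cite[Section 2]{Lew}). These functions form a copy of $V_{(n-k,k)}$. We also use Young's rule (see \cite{Sagan}): $V_\tau$ occurs in the Young permutation module of shape $\mu$ if and only if $\tau$ dominates $\mu$.

\begin{lemma}[Caputo, Liggett and Richthammer \cite{CLR}]\label{lem:clr}
If $\tau\ne(n)$, then $\lmin(G,\tau)\ge\lambda_2(G)$.
\end{lemma}

For $t>0$, let $G_t$ be the weighted graph whose weights are the off-diagonal entries of the symmetric stochastic matrix $e^{-tL(G)}$. Its degrees are at most $1$, and $L(G_t)=I-e^{-tL(G)}$. The next result is a consequence of the octopus inequality of \cite{CLR}.

\begin{lemma}[Hermon, Kozma and Salez {\cite[Proposition 3]{HKS}}]\label{lem:heat}
For every connected weighted graph $G$ and every $t>0$, we have $\Delta_{G_t}\preceq t\Delta_G$ in every orthogonal representation of $S_n$.
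\end{lemma}

\begin{lemma}[Batson, Spielman and Srivastava {\cite[Theorem 1.1 with $d=4$]{BSS}}]\label{lem:bss}
Every weighted graph $H$ on $r$ vertices has a reweighted subgraph $H'$ with at most $4r$ edges such that $L(H)\preceq L(H')\preceq9L(H)$.
\end{lemma}

For $A\subset[n]$ and $f\in\R^n$, let
\[
\cE_A(f)=\sum_{\{x,y\}\subset[n]\setminus A}w_{xy}(f(x)-f(y))^2 .
\]
If $f$ vanishes on $A$, then
\begin{equation}\label{eq:EA}
\cE_A(f)=\ip{f}{L(G)f}-\sum_xf(x)^2w(x,A).
\end{equation}
We use Garland's decomposition in the following form (compare \cite[Section 3]{Lew} and \cite[Section 5]{Alon}).

\begin{lemma}\label{lem:local}
Let $k=n-\tau_1\ge1$. There are a finite indexed family $\cF$ of pairs $(A,f)\in\binom{[n]}{k-1}\times\R^n$ and a probability distribution $q$ on $\binom{[n]}{k}$ such that each $f$ vanishes on $A$ and has sum zero,
\[
\lmin(G,\tau)\ge\sum_{\cF}\cE_A(f),
\]
and, for every function $F(A,x)$,
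\begin{equation}\label{eq:average}
\sum_{\cF}\sum_{x\notin A}f(x)^2F(A,x)=\sum_Sq(S)\sum_{x\in S}F(S\setminus\{x\},x).
\end{equation}
In particular, $\sum_\cF\|f\|^2=k$.
\end{lemma}

\begin{proof}
Let $\Omega_j$ be the set of $j$-tuples of distinct vertices. By Young's rule, $V_\tau$ occurs in $\R^{\Omega_k}$ and not in $\R^{\Omega_{k-1}}$. Let $\phi$ be a unit eigenvector for $\lmin(G,\tau)$ in a copy of $V_\tau$ in $\R^{\Omega_k}$. Summing over one coordinate is an equivariant map to $\R^{\Omega_{k-1}}$, so it annihilates $\phi$.

For each way of fixing $k-1$ of the coordinates, let $A$ be the set of fixed values, and let $f$ be $\phi$ as a function of the free coordinate, extended by zero on $A$. Let $q(S)$ be the sum of $\phi^2$ over the orderings of $S$. Then \eqref{eq:average} is immediate. Finally, $\ip{\phi}{\Delta_G\phi}$ is a sum of non-negative terms, one for each pair of tuples related by a transposition, and $\sum_\cF\cE_A(f)$ is the sum of the terms in which the two tuples differ in exactly one coordinate.
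\end{proof}

We include Alon's bound with its short proof.

\begin{lemma}[Alon {\cite[Theorem 1.7]{Alon}}]\label{lem:alon}
If $1\le k=n-\tau_1\le n/2$, then $\lmin(G,\tau)\ge k\lambda_2(G)/8$.
\end{lemma}

\begin{proof}
Let $\lambda_2(G)=1$ and $P=e^{-3L(G)}$, so that $P\preceq J/n+e^{-3}I$. Apply Lemma \ref{lem:local} to $G_3$. By Lemma \ref{lem:heat}, \eqref{eq:EA} and \eqref{eq:average},
\[
3\lmin(G,\tau)\ge(1-e^{-3})k-\max_{|S|=k}\ip{1_S}{P1_S}\ge k(1-2e^{-3}-k/n)\ge3k/8. \qedhere
\]
\end{proof}

\section{A weighted Garland-type argument}\label{sec:garland}

The goal of this section is the following estimate.

\begin{proposition}\label{prop:low}
If $k=n-\tau_1\ge1$ and $n/k$ exceeds a suitable absolute constant, then every weighted graph $G$ on $[n]$ satisfies
\[
\lmin(G,\tau)\ge\left(1-\frac{60}{\log^2(n/k)}\right)k\lambda_2(G).
\]
\end{proposition}

Write $L=L(G)$ and $\rho=k/n$. We first attach a weight function to each set of frozen tokens. Property (d) below is responsible for the cancellation.

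\begin{lemma}\label{lem:weights}
Suppose that $\lambda_2(G)\ge1$ and that all degrees are at most $D$, where $D\ge1$. Let $\rho\le1/4$ and $0<\delta<1$. Then there are positive vectors $h_A\in\R^n$, for $A\in\binom{[n]}{k-1}$, such that
\begin{enumerate}
\item[(a)] $\|h_A\|^2\le2k/\delta$;
\item[(b)] $(Lh_A)(x)/h_A(x)\ge\max\{1-\delta-3\sqrt\rho/h_A(x),\,-1-\delta\}$ for all $x$;
\item[(c)] $w(x,A)\le6D^{3/2}h_A(x)$ for all $x$;
\item[(d)] for every $k$-set $S$ and all distinct $x,y\in S$,
\[
\frac{h_{S\setminus\{x\}}(y)}{h_{S\setminus\{x\}}(x)}+\frac{h_{S\setminus\{y\}}(x)}{h_{S\setminus\{y\}}(y)}\ge2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=L-(1-\delta)I+2J/n$. Writing $\bar h$ for the average of the entries of $h$, we have $\ip{h}{Mh}\ge\delta\|h\|^2+n\bar h^2$. Therefore the function
\[
\Phi_A(h)=\sum_x(1_A(x)+\rho)\log h(x)-\tfrac12\ip{h}{Mh}
\]
attains its maximum on $(0,\infty)^n$. Let $h=h_A$ be a maximizer. Then
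\begin{equation}\label{eq:EL}
(Mh)(x)=\frac{1_A(x)+\rho}{h(x)}\qquad\text{for all }x.
\end{equation}
Hence $\ip{h}{Mh}=|A|+\rho n\le2k$, which gives (a) and $\bar h^2\le2\rho$. By \eqref{eq:EL},
\[
\frac{(Lh)(x)}{h(x)}\ge1-\delta-\frac{2\bar h}{h(x)}+\frac{\rho}{h(x)^2}.
\]
We have $2\bar h\le3\sqrt\rho$, and the last two terms add up to at least $-\bar h^2/\rho\ge-2$. This proves (b).

For $a\in A$, \eqref{eq:EL} gives $1\le Dh(a)^2+2\bar h\,h(a)$. Since $\bar h\le1/\sqrt2$, this forces $h(a)\ge1/(2\sqrt D)$. By (b),
\[
\frac{w(x,A)}{2\sqrt D}\le\sum_yw_{xy}h(y)\le Dh(x)-(Lh)(x)\le3Dh(x),
\]
which is (c).

For (d), let $A=S\setminus\{x\}$ and $A'=S\setminus\{y\}$. Maximality gives $(\Phi_A-\Phi_{A'})(h_A)\ge(\Phi_A-\Phi_{A'})(h_{A'})$. Since $(\Phi_A-\Phi_{A'})(h)=\log(h(y)/h(x))$, the two fractions in (d) have product at least $1$, and so their sum is at least $2$.
\end{proof}

For $x\notin A$, define
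\[
U_A(x)=\sum_{y\in A}w_{xy}\left(\frac{h_A(y)}{h_A(x)}-1\right),\qquad
W_A(x)=\sum_{y\notin A}w_{xy}\left(1-\frac{h_A(y)}{h_A(x)}\right).
\]
Note that $W_A(x)=(Lh_A)(x)/h_A(x)+U_A(x)$. The next lemma consists of the ground state inequality and an Agmon-type estimate.

\begin{lemma}\label{lem:hardy}
If $f\in\R^n$ vanishes on $A$, then $\cE_A(f)\ge\sum_{x\notin A}f(x)^2W_A(x)$, and
\[
\mathcal I_A(f):=\sum_{\{x,y\}\subset[n]\setminus A}w_{xy}|f(x)f(y)|\log^2\frac{h_A(y)}{h_A(x)}\le4\cE_A(f)-2\sum_{x\notin A}f(x)^2W_A(x).
\]
\end{lemma}

\begin{proof}
Fix $x,y\notin A$. Let $a=f(x)$, $b=f(y)$, $s=\log(h_A(y)/h_A(x))$ and $z=a^2(1-e^s)+b^2(1-e^{-s})$. By the AM--GM inequality, $(a-b)^2\ge z$ and
\[
2a^2+2b^2-z=a^2(1+e^s)+b^2(1+e^{-s})\ge4|ab|\cosh(s/2)\ge4ab+\tfrac12|ab|s^2 .
\]
Thus $|ab|s^2\le4(a-b)^2-2z$. Now multiply both inequalities by $w_{xy}$ and sum over all pairs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:low}]
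Let $\lambda_2(G)=1$ and $T=\log(n/k)$. All asymptotic notation refers to $T\to\infty$ and is uniform in the other data. Set
\[
\delta=T^{-3},\qquad D=2T^3,\qquad\eta=T^{-8},\qquad\varepsilon=T^3\sqrt\rho,\qquad R=\log\frac\eta\varepsilon=\frac T2-11\log T.
\]
Let $G'$ be the graph $G_\delta$ with its weights divided by $1-e^{-\delta}$. Then $\lambda_2(G')=1$, the degrees of $G'$ are at most $D$, and $\lmin(G,\tau)\ge(1-\delta)\lmin(G',\tau)$ by Lemma \ref{lem:heat}. We apply Lemmas \ref{lem:local} and \ref{lem:weights} to $G'$, and from now on $w$ and $L$ refer to $G'$. Put $\cE=\sum_\cF\cE_A(f)$. Since $6\pi^2<60$, it suffices to show that
\begin{equation}\label{eq:goal}
\cE\ge\bigl(1-(6\pi^2+o(1))T^{-2}\bigr)k.
\end{equation}
We may assume that $\cE\le k$.

Let $\vartheta_A(x)$ be the point of $[0,\pi/2]$ nearest to $\frac{\pi}{2R}\log(h_A(x)/\varepsilon)$. For $(A,f)\in\cF$, put $f_1=f\sin\vartheta_A$ and $f_2=f\cos\vartheta_A$. Then $\|f_1\|^2+\|f_2\|^2=\|f\|^2$. Also, $f_1$ vanishes where $h_A\le\varepsilon$, and $f_2$ vanishes where $h_A\ge\eta$. Expanding the squares gives
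\begin{align}
\cE_A(f_1)+\cE_A(f_2)&=\cE_A(f)+2\sum_{\{x,y\}\subset[n]\setminus A}w_{xy}f(x)f(y)\bigl(1-\cos(\vartheta_A(x)-\vartheta_A(y))\bigr)\nonumber\\
&\le\cE_A(f)+\frac{\pi^2}{4R^2}\,\mathcal I_A(f).\label{eq:ims}
\end{align}
By (d), $\sum_{x\in S}U_{S\setminus\{x\}}(x)\ge0$ for every $k$-set $S$. So (b) and \eqref{eq:average} give $\sum_\cF\sum_{x\notin A}f(x)^2W_A(x)\ge-(1+\delta)k$. By Lemma \ref{lem:hardy},
\begin{equation}\label{eq:I}
\sum_\cF\mathcal I_A(f)\le4\cE+2(1+\delta)k\le(6+2\delta)k.
\end{equation}

We next bound $\cE_A(f_2)$. We have $|f_2-f|\le|f|$, and $f_2-f$ is supported on $\{h_A>\varepsilon\}$. By (a), this set has at most $2k/(\delta\varepsilon^2)=2nT^{-3}$ elements. As $f$ has sum zero, the Cauchy--Schwarz inequality gives $(\sum_xf_2(x))^2\le2nT^{-3}\|f\|^2$. Hence, by \eqref{eq:EA}, $L\succeq I-J/n$ and (c),
\begin{equation}\label{eq:far}
\cE_A(f_2)\ge\|f_2\|^2-2T^{-3}\|f\|^2-6D^{3/2}\eta\|f\|^2=\|f_2\|^2-O(T^{-3})\|f\|^2.
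\end{equation}

For $f_1$, Lemma \ref{lem:hardy} and (b) give
\begin{equation}\label{eq:near}
\cE_A(f_1)\ge(1-4T^{-3})\|f_1\|^2+\sum_{x\notin A}f(x)^2\sin^2\vartheta_A(x)\,U_A(x).
\end{equation}
Fix a $k$-set $S$, and call $x\in S$ \emph{remote} if $h_{S\setminus\{x\}}(x)<\eta$. Expand $\sum_{x\in S}\sin^2\vartheta_{S\setminus\{x\}}(x)\,U_{S\setminus\{x\}}(x)$ as a sum over pairs $\{x,y\}\subset S$. If neither $x$ nor $y$ is remote, both sines equal $1$, and the pair contributes a non-negative amount by (d). Any other pair contributes at least $-2w_{xy}$. By (c), the pairs containing a remote vertex have total weight at most $6D^{3/2}\eta k$. Therefore, by \eqref{eq:average}, the last terms in \eqref{eq:near} add up over $\cF$ to at least $-O(T^{-3})k$.

Summing \eqref{eq:ims}, \eqref{eq:far} and \eqref{eq:near} over $\cF$ and using \eqref{eq:I}, we obtain
\[
\cE+\frac{\pi^2}{4R^2}(6+2\delta)k\ge(1-O(T^{-3}))k.
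\]
Since $4R^2=(1-o(1))T^2$, this is \eqref{eq:goal}.
\end{proof}

\section{A de Finetti-type argument}\label{sec:definetti}

We now turn to the partitions that are not covered by Lemma \ref{lem:alon}.

\begin{proposition}\label{prop:high}
There is an absolute constant $c>0$ such that $\lmin(G,\tau)\ge cn\lambda_2(G)$ for every weighted graph $G$ on $[n]$ and every $\tau\vdash n$ with $\tau_1\le n/2$.
\end{proposition}

The main step converts a vector of $V_\tau$ into a random positive semidefinite matrix, whose squared entries reflect the action of transpositions along a prescribed sparse graph. For $B\subset[n]$, let $S_B$ be the group of permutations of $B$.

\begin{lemma}\label{lem:measure}
Let $A_1,\dots,A_r\subset[n]$ be disjoint $m$-sets, and let $\chi\in V_\tau$ be a unit vector fixed by every $S_{A_i}$. For $i\ne j$, put $K_{ij}=\ip{\chi}{(x\,y)\chi}$, where $x\in A_i$ and $y\in A_j$. Let $\Gamma$ be a graph on $[r]$ with edge weights $p_e>0$ such that $\sum_{e\ni i}p_e\le1$ for all $i$, and let $1\le\ell<n$. Then there is a random positive semidefinite matrix $X\in\C^{r\times r}$ such that
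\begin{enumerate}
\item[(a)] $X_{ii}\le n/(n-\ell)$ and $\E X_{ii}=1$ for all $i$;
\item[(b)] $\sum_{i,j}|X_{ij}|^2\le(n/m)^2\,\tau_1/(n-\ell)$;
\item[(c)] $\E|X_{ij}|^2\ge K_{ij}-2n/(m\ell p_e)$ for every edge $e=\{i,j\}$ of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Complete $A_1,\dots,A_r$ to a partition $A_1,\dots,A_M$ of $[n]$ by adding singletons. Let $e_1,\dots,e_M$ be the standard basis of $\C^M$, and let $E_{ij}=e_ie_j^*$. Let $\xi\in(\C^M)^{\otimes n}$ be the basis tensor whose $x$-th factor is $e_i$ for $x\in A_i$. Its stabilizer $Y=\prod_iS_{A_i}$ fixes $\chi$, so
\[
\Psi=|S_n/Y|^{-1/2}\sum_{\sigma\in S_n/Y}\sigma\xi\otimes\sigma\chi\ \in\ (\C^M)^{\otimes n}\otimes V_\tau
\]
is a well defined $S_n$-invariant unit vector. For a matrix $Z$, write $Z^{(a)}$ for $Z$ acting on the $a$-th factor. Let $i,j\le r$ be distinct. We have $\sum_aE_{ii}^{(a)}\Psi=m\Psi$. The self-adjoint operator $\sum_{a\ne b}E_{ij}^{(a)}E_{ji}^{(b)}$ commutes with $S_n$ and maps $\xi$ to $\sum_{x\in A_i,y\in A_j}(x\,y)\xi$, so its expectation in $\Psi$ is $m^2K_{ij}$. By symmetry, for all $a\ne b$,
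\begin{equation}\label{eq:marginals}
\ip{\Psi}{E_{ii}^{(a)}\Psi}=\frac mn,\qquad\ip{\Psi}{E_{ij}^{(a)}E_{ji}^{(b)}\Psi}=s_{ij}:=\frac{m^2K_{ij}}{n(n-1)}.
\end{equation}

For each edge $e=\{i,j\}$ with $i<j$ and each $\omega\in\C$ with $\omega^4=1$, let
\[
\Pi_{e,\omega}=\frac{p_e}4(e_i+\omega e_j)(e_i+\omega e_j)^*.
\]
Then $\sum_\omega\Pi_{e,\omega}=p_e(E_{ii}+E_{jj})$ and $\sum_\omega\omega\Pi_{e,\omega}=p_eE_{ij}$. The matrix $\Pi_0=I-\sum_{e,\omega}\Pi_{e,\omega}$ is positive semidefinite. For a sequence $o=(o_1,\dots,o_\ell)$ of indices of these matrices, let
\[
\Psi_o=(\Pi_{o_1}^{1/2})^{(1)}\cdots(\Pi_{o_\ell}^{1/2})^{(\ell)}\Psi .
\]
Choose $o$ at random with probability $\|\Psi_o\|^2$, and define $\varrho\in\C^{M\times M}$ by
\[
\operatorname{tr}(\varrho Z)=\ip{\Psi_o}{Z^{(n)}\Psi_o}/\|\Psi_o\|^2\qquad\text{for all }Z.
\]
This matrix is positive semidefinite and has trace $1$. By symmetry, $Z^{(n)}$ may be replaced here by the average of $Z^{(a)}$ over $a>\ell$. Let $X$ be the leading $r\times r$ block of $(n/m)\varrho$.

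For a unit vector $u\in\C^M$, let $N_u=\sum_a(uu^*)^{(a)}$ and $N_u'=\sum_{a>\ell}(uu^*)^{(a)}$. Suppose that $\Psi$ lies in the sum of the eigenspaces of $N_u$ with eigenvalues at most $b$. Then the same holds for $N_u'$, since the two operators commute and $N_u'\preceq N_u$. Operators on the first $\ell$ factors commute with $N_u'$, so we get $u^*\varrho u\le b/(n-\ell)$. Taking $u=e_i$ and $b=m$, and using \eqref{eq:marginals}, proves (a).

For any $u$, we may take $b=\tau_1$. Indeed, the $j$-eigenspace of $N_u$ in $(\C^M)^{\otimes n}$ is a sum of Young permutation modules whose shapes have first row at least $j$. If $j>\tau_1$, it contains no copy of $V_\tau$, so its tensor product with $V_\tau$ has no non-zero invariant vector. Hence $\operatorname{tr}\varrho^2\le\|\varrho\|\le\tau_1/(n-\ell)$, which proves (b).

For (c), we may assume that $i<j$ and $K_{ij}\ge0$. Let $y_a=\omega/p_e$ if $o_a=(e,\omega)$ for some $\omega$, and $y_a=0$ otherwise. Put $y=\ell^{-1}\sum_{a\le\ell}y_a$ and $z=\operatorname{tr}(\varrho E_{ij})$. By \eqref{eq:marginals}, for distinct $a,b\le\ell$,
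\[
\E\,\overline{y_a}z=\E\,\overline{y_a}y_b=s_{ij},\qquad\E|y_a|^2=\frac{2m}{np_e}.
\]
Since $|z|^2\ge2\operatorname{Re}(\bar yz)-|y|^2$, it follows that
\[
\E|z|^2\ge2s_{ij}-\frac{\ell-1}{\ell}s_{ij}-\frac{2m}{n\ell p_e}\ge\frac{m^2}{n^2}K_{ij}-\frac{2m}{n\ell p_e}.
\]
As $|X_{ij}|=(n/m)|z|$, this proves (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:high}]
Let $\lambda_2(G)=1$, and let $\alpha>0$ be a small absolute constant. The constants in the $O(\cdot)$ notation do not depend on $\alpha$. Set $m=\lceil\alpha^{-2}\rceil$, and choose positive constants $t$, $\delta$ and $c$, in this order, such that
\[
me^{-t}\le\alpha^2/4,\qquad 2\cdot9^3m^2\delta\le\alpha,\qquad 2tc/\delta\le\alpha^2/2,\qquad c<\alpha^2/(4m).
\]
Suppose, for contradiction, that a unit vector $\psi\in V_\tau$ satisfies $\ip{\psi}{\Delta_G\psi}\le cn$. By Lemma \ref{lem:clr}, $n\ge1/c>4m/\alpha^2$.

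\emph{Step 1: clusters.} Let $d(x,y)=\ip{\psi}{(1-(x\,y))\psi}=\frac12\|\psi-(x\,y)\psi\|^2$, with $d(x,x)=0$. Writing $(y\,z)=(x\,y)(x\,z)(x\,y)$ shows that
\begin{equation}\label{eq:triangle}
d(y,z)\le9\max\{d(x,y),d(x,z)\}.
\end{equation}
Call $x$ and $y$ \emph{close} if $d(x,y)\le\delta$. Let $P=e^{-tL(G)}$. Then $J/n\preceq P\preceq J/n+e^{-t}I$, so all entries of $P$ are at most $1/n+e^{-t}$. Lemma \ref{lem:heat} gives $\sum_{x,y}P_{xy}d(x,y)\le2tcn$. Hence the sum of $P_{xy}$ over the pairs $(x,y)$ that are not close is at most $\alpha^2n/2$.

Choose a maximal family of disjoint $m$-sets $A_1,\dots,A_r$, each consisting of vertices close to a common vertex. Let $U$ be the set of uncovered vertices. Every vertex is close to fewer than $m$ elements of $U$, so
\[
\frac{|U|^2}{n}\le\ip{1_U}{P1_U}\le m|U|\left(\frac1n+e^{-t}\right)+\frac{\alpha^2n}{2}\le\alpha^2n.
\]
Thus $|U|\le\alpha n$.

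\emph{Step 2: a sparse graph on the clusters.} Let $H$ be the weighted graph on $[r]$ in which $\{i,j\}$ has weight $m^{-1}\sum P_{xy}$, the sum being over the close pairs $x\in A_i$, $y\in A_j$. Its degrees are at most $1$. Let $\Gamma$ be the graph given by Lemma \ref{lem:bss}, with its weights divided by $9$. It has at most $4r$ edges, its weights satisfy $\sum_{e\ni i}p_e\le1$, and $L(H)\preceq9L(\Gamma)$.

Let $v_1,\dots,v_r$ be vectors of norm at most $2$ in a Euclidean space. Put $\tilde v_x=v_i$ for $x\in A_i$ and $\tilde v_x=0$ for $x\in U$. The pairs that meet $U$ or are not close have total $P$-weight $O(\alpha n)$. Since $I-P\succeq\frac12(I-J/n)$, we obtain
\begin{align}
\frac12\Bigl(m\sum_i\|v_i\|^2-\frac{m^2}{n}\Bigl\|\sum_iv_i\Bigr\|^2\Bigr)&\le\sum_{x<y}P_{xy}\|\tilde v_x-\tilde v_y\|^2\nonumber\\
&\le9m\sum_{e=\{i,j\}}p_e\|v_i-v_j\|^2+O(\alpha n).\label{eq:poincare}
\end{align}

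\emph{Step 3: symmetrization.} For $i\in[r]$ and for an edge $e=\{i,j\}$ of $\Gamma$, let $Q_i$ and $Q_e$ be the orthogonal projections of $V_\tau$ onto the vectors fixed by $S_{A_i}$ and by $S_{A_i\cup A_j}$, respectively. If $B$ is one of these sets $A_i$ or $A_i\cup A_j$, then $d\le9^3\delta$ on $B\times B$, by \eqref{eq:triangle}. The operator $\sum_{\{x,y\}\subset B}(1-(x\,y))$ has non-negative integer eigenvalues, and its kernel consists of the $S_B$-fixed vectors. Hence $\ip{\psi}{(1-Q_i)\psi}$ and $\ip{\psi}{(1-Q_e)\psi}$ are at most $2\cdot9^3m^2\delta\le\alpha$. So the operator
\[
\sum_i(1-Q_i)+\sum_ep_e(1-Q_e)
\]
has an eigenvalue at most $2\alpha r$. The $Q_i$ commute with each other and with every $Q_e$. We can therefore choose a corresponding unit eigenvector $\chi$ with $Q_i\chi\in\{\chi,0\}$ for all $i$.

Call $i$ \emph{good} if $Q_i\chi=\chi$, and put $\beta_e=\ip{\chi}{(1-Q_e)\chi}$. At most $2\alpha r$ indices are not good, and $\sum_ep_e\beta_e\le2\alpha r$. If an endpoint of $e$ is not good, then $\beta_e=1$. For $e=\{i,j\}$, $x\in A_i$ and $y\in A_j$, we have $(x\,y)\succeq2Q_e-1$, and so $\ip{\chi}{(x\,y)\chi}\ge1-2\beta_e$.

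\emph{Step 4: the contradiction.} Apply Lemma \ref{lem:measure} to $\chi$, the good clusters, the subgraph of $\Gamma$ that they induce, and $\ell=\lceil\alpha n\rceil$. By the Schur product theorem, there are vectors $v_i$, for good $i$, with $\ip{v_i}{v_j}=|X_{ij}|^2$. Let $v_i=0$ for the other indices. By (a), $\|v_i\|^2\le1+O(\alpha)$, and $\E\|v_i\|^2\ge1$ for good $i$. Together with (b), this shows that the expectation of the left-hand side of \eqref{eq:poincare} is at least
\[
\frac12\left((1-O(\alpha))n-\frac{n\tau_1}{n-\ell}\right)\ge\left(\frac14-O(\alpha)\right)n.
\]
On the other hand, every edge $e=\{i,j\}$ of $\Gamma$ satisfies
\[
\E\|v_i-v_j\|^2\le O(\alpha)+4\beta_e+4\alpha/p_e .
\]
This follows from (c) if both endpoints are good, and from $\beta_e=1$ otherwise. Since $\Gamma$ has at most $4r$ edges and $mr\le n$, the expectation of the right-hand side of \eqref{eq:poincare} is $O(\alpha n)$. This is a contradiction when $\alpha$ is small enough.
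\end{proof}

It remains to put the three ranges together.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:specht}]
For $n/k$ above an absolute constant, Theorem \ref{thm:specht} follows from Proposition \ref{prop:low}. For bounded $n/k$, Lemma \ref{lem:alon} and Proposition \ref{prop:high} give $\lmin(G,\tau)\ge ck\lambda_2(G)$, which suffices if $C$ is large enough. Theorem \ref{thm:main} is obtained by taking $\tau=(n-k,k)$ in Theorem \ref{thm:specht} and Proposition \ref{prop:low}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mixing}]
On $V_\tau$, the element $\Delta_{K_n}$ acts as the scalar $\binom n2-s$, where $s$ is the sum of the contents of the boxes of $\tau$ (see \cite{DS}). With $k=n-\tau_1$, we have $s\ge\binom{n-k}2-\binom{k+1}2$, so this scalar is at most $nk$. The first assertion now follows from Theorem \ref{thm:specht}. By \cite[Lemma 6]{AK}, an inequality $\Delta_G\succeq a\Delta_{K_n}$ implies that the mixing time is $O(\log n/(an))$. This gives the second assertion.
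\end{proof}

\section{Extremal examples}\label{sec:examples}

In this section we prove Theorem \ref{thm:sharp}. Identify a function $\phi$ on $k$-sets with the multi-affine polynomial $\sum_S\phi(S)\prod_{x\in S}z_x$, so that the monomials are orthonormal. Condition \eqref{eq:balanced} says that $\sum_x\partial_x\phi=0$; we call such polynomials \emph{balanced}. We have $\sum_x\|\partial_x\phi\|^2=k\|\phi\|^2$ and, for a simple graph $G$ with edge set $E$,
\begin{equation}\label{eq:poly}
\ip{\phi}{L_k(G)\phi}=\sum_{\{x,y\}\in E}\bigl(\|\partial_x\phi-\partial_y\phi\|^2-2\|\partial_x\partial_y\phi\|^2\bigr).
\end{equation}

Let $N=400k$, and let $\mathcal M$ be a perfect matching on $4N$ vertices, with variables $u_1,\dots,u_{4N}$. Give each edge a positive end and a negative end, and let $\mathcal D=\sum_i\pm\partial/\partial u_i$, with these signs. The gain in our examples comes from the following lemma.

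\begin{lemma}\label{lem:matching}
For $k\ge2$, there is a balanced multi-affine polynomial $\psi(u_1,\dots,u_{4N})$, homogeneous of degree $k$ and of norm $1$, such that
\[
\ip{\psi}{L_k(\mathcal M)\psi}-\frac{\|\mathcal D\psi\|^2}{2N}\le-\frac k{200}.
\]
\end{lemma}

\begin{proof}
Split $\mathcal M$ into $N$ blocks of two edges. In a block with edges $\{x,x'\}$ and $\{y,y'\}$, where $x$ and $y$ are positive, let
\[
s=\tfrac12(u_x+u_y-u_{x'}-u_{y'}),\qquad d=\tfrac1{\sqrt3}\left(\tfrac12(u_x+u_{x'})(u_y+u_{y'})-u_xu_{x'}-u_yu_{y'}\right).
\]
The polynomials $1,s,d$ are balanced and orthonormal. They are eigenvectors of $\Delta_{\mathcal M}$ with eigenvalues $0,2,0$, and $\mathcal Ds=2$, $\mathcal Dd=2s/\sqrt3$. Let $\psi_{a,b}$ be the normalized sum of all products that take the factor $s$ from $a$ blocks and the factor $d$ from $b$ other blocks. It is balanced, it has eigenvalue $2a$, and counting products gives
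\[
\tfrac12\mathcal D\psi_{a,b}=\sqrt{a(N-a-b+1)}\,\psi_{a-1,b}+\sqrt{b(a+1)/3}\,\psi_{a+1,b-1}.
\]
Take $b=\lfloor k/4\rfloor$, $a=k-2b\ge2$ and $\psi=(\psi_{a,b}+\psi_{a-2,b+1})/\sqrt2$. Then $\ip{\psi}{L_k(\mathcal M)\psi}=2(a-1)$. Keeping only the coefficients of $\psi_{a-1,b}$ and $\psi_{a-3,b+1}$ in $\mathcal D\psi$, we get
\[
\tfrac12\|\mathcal D\psi\|^2\ge2(a-1)(N-k)+2\sqrt{a(a-1)(b+1)(N-k)/3}.
\]
Since $a(a-1)(b+1)\ge k^3/32$ and $N-k=399k$, the right-hand side is at least $2(a-1)N-2k^2+4k^2$. Dividing by $N$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
For the complete graph, $\lk(K_n)=k(n-k+1)\le(1-k/(2n))\,k\lambda_2(K_n)$. This settles the case of bounded $n/k$, so we may assume that $n/k$ is large.

Let $\varepsilon>0$ be a small absolute constant, and let $R$ be a large integer. The constants in $O(\cdot)$ do not depend on $\varepsilon$, and $o(1)$ refers to $R\to\infty$, uniformly in $k$. Set $p=\lceil\sqrt{R/\varepsilon}\,\rceil$ and $\Lambda=p^4$.

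\emph{Step 1: towers.} A \emph{tower} is a graph with levels $0,\dots,R$, of sizes
\[
m_0=1,\qquad m_1=\Lambda+p,\qquad m_j=2m_1(1+1/p)\,4^{j-2}\quad(2\le j\le R).
\]
The vertex of level $0$, the \emph{root}, is adjacent to all of level $1$. For $j\ge2$, levels $j-1$ and $j$ are joined by a biregular bipartite graph in which the vertices of level $j$ have degree $\Lambda$. So a vertex of level $1$ has $2\Lambda(1+1/p)$ neighbours in level $2$, and for $2\le j<R$ a vertex of level $j$ has $4\Lambda$ neighbours in level $j+1$.

Let $g$ take the value $g_0=1$ at the root and $g_j=2^{1-j}p/m_1$ on level $j\ge1$. A level by level check shows that $g$ is an eigenvector, with eigenvalue $\Lambda$, of the matrix obtained from the Laplacian of the tower by adding $2\Lambda$ to the diagonal entries of level $R$. Therefore, summing over the edges and vertices of the tower,
\begin{equation}\label{eq:Q}
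\begin{split}
Q(f)&:=\sum_{\{x,y\}}(f(x)-f(y))^2+2\Lambda\sum_{x\text{ in level }R}f(x)^2-\Lambda\sum_xf(x)^2\\
&\phantom{:}=\sum_{\{x,y\}}g(x)g(y)\left(\frac{f(x)}{g(x)}-\frac{f(y)}{g(y)}\right)^2.
\end{split}
\end{equation}
For $j\ge2$, we have $m_jg_j^2=\mu:=p(p+1)/(2m_1)$, and $1/(2p^2)\le\mu\le1/p^2$. Also $m_1g_1^2\le1/p^2$, so $\theta:=\|g\|^{-2}$ lies in $[1-\varepsilon,1]$.

The sum of $g(x)g(y)$ over the edges between levels $j$ and $j+1$ equals $p$ for $j=0$, and $2\Lambda\mu\ge p^2$ for $j\ge1$. Let $y_j$ be the average of $f/g$ on level $j$. By \eqref{eq:Q}, biregularity and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:resistance}
Q(f)\ge\frac{(y_R-y_0)^2}{1/p+R/p^2}\ge\frac{(y_R-y_0)^2}{2\varepsilon}.
\end{equation}

\emph{Step 2: the graph.} Take $4N$ towers, one for each vertex of $\mathcal M$, and join their roots by the edges of $\mathcal M$. Let $V^+$ and $V^-$ be the unions of the last levels of the positive and of the negative towers. Each has $\nu=2Nm_R$ vertices. Put $\beta=\lfloor2(1-5\varepsilon)/\mu\rfloor$, so that $\beta\le4p^2=o(\Lambda)$ and $\beta\mu=2-O(\varepsilon)$. Add a set $Z$ of further vertices, and three sets of \emph{hubs}:
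\begin{itemize}
\item a set $B^+$ of $\beta$ hubs adjacent to all of $V^+$;
\item a set $B^-$ of $\beta$ hubs adjacent to all of $V^-$;
\item a set $B^0$ of $2\Lambda-\beta$ hubs adjacent to all of $V^+\cup V^-\cup Z$.
\end{itemize}
The number $n_R$ of vertices outside $Z$ is of order $\nu$, that is, of order $k\Lambda4^R$. Take the largest $R$ with $n_R\le n$, and let $|Z|=n-n_R$. Then $|Z|=O(\nu)$, $4^R\le n/k$, and $R\to\infty$ as $n/k\to\infty$. We have obtained a connected simple graph $G$ on $n$ vertices.

Write $\sigma_h$ for the sum of $f$ over the neighbours of a hub $h$. Then
\begin{equation}\label{eq:form}
\begin{split}
\ip{f}{(L(G)-\Lambda I)f}={}&\sum_{\text{towers}}Q(f)+\sum_{\{x,x'\}\in\mathcal M}(f(x)-f(x'))^2+(\Lambda-\beta)\sum_{x\in Z}f(x)^2\\
&+\sum_{\text{hubs }h}\bigl((\deg h-\Lambda)f(h)^2-2f(h)\sigma_h\bigr).
\end{split}
\end{equation}

\emph{Step 3: $\lambda_2(G)\ge\Lambda$.} It is enough to show that \eqref{eq:form} is non-negative on the hyperplane where $f$ has sum zero over $V^+\cup V^-\cup Z$. There the hubs in $B^0$ contribute non-negative terms. Let $\sigma_\pm$ be the sum of $f$ over $V^\pm$. Completing squares, the other hubs contribute at least
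\[
-\frac{\beta(\sigma_+^2+\sigma_-^2)}{\nu-\Lambda}=-\frac{\beta(\sigma_++\sigma_-)^2}{2(\nu-\Lambda)}-\frac{\beta(\sigma_+-\sigma_-)^2}{2(\nu-\Lambda)}.
\]
We have $(\sigma_++\sigma_-)^2\le|Z|\sum_{x\in Z}f(x)^2$. Since $|Z|=O(\nu)$, $\Lambda=o(\nu)$ and $\beta=o(\Lambda)$, the first term on the right is absorbed by the third sum in \eqref{eq:form}.

For an edge $e$ of $\mathcal M$, let $t_e$ be the value of $y_R$ in its positive tower minus the value of $y_R$ in its negative tower. By \eqref{eq:resistance} and the Cauchy--Schwarz inequality, the first two sums in \eqref{eq:form} add up to at least $\sum_et_e^2/(1+4\varepsilon)$. Also $\sigma_+-\sigma_-=m_Rg_R\sum_et_e$, so $(\sigma_+-\sigma_-)^2\le\nu\mu\sum_et_e^2$. The claim follows because
\[
\frac{\beta\mu\nu}{2(\nu-\Lambda)}\le(1-5\varepsilon)(1+o(1))\le\frac1{1+4\varepsilon}.
\]

\emph{Step 4: a test function.} Let $\psi$ be given by Lemma \ref{lem:matching}, and let $\chi=\mathcal D\psi$. By the Cauchy--Schwarz inequality, $\|\chi\|^2\le4Nk$. Regard $\psi$ and $\chi$ as polynomials in the $z_x$, by substituting $u_i=\sqrt\theta\sum_xg(x)z_x$, with the sum over the $i$-th tower. These linear forms have norm $1$, disjoint supports and equal coefficient sums. So the substitution preserves inner products and the property of being balanced. Define
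\[
\phi=\psi+\kappa\zeta\chi,\qquad\text{where}\quad\zeta=\sum_{h\in B^+}z_h-\sum_{h\in B^-}z_h\quad\text{and}\quad\kappa=\frac{\sqrt\theta\,g_R}{4N}.
\]
Then $\phi$ is balanced, multi-affine and homogeneous of degree $k$. Moreover, $\|\kappa\zeta\chi\|^2=2\beta\kappa^2\|\chi\|^2\le2\beta g_R^2=o(1)$, so $\|\phi\|^2=1+o(1)$.

By \eqref{eq:poly}, $\ip{\phi}{(L_k(G)-k\Lambda I)\phi}$ is at most the value of the form \eqref{eq:form} at the vector-valued function $f(x)=\partial_x\phi$, minus $2\sum_{\{x,x'\}\in\mathcal M}\|\partial_x\partial_{x'}\phi\|^2$. We estimate the terms one at a time.

On each tower, $f$ is $g$ times a fixed polynomial, so $Q(f)=0$. Also, $f$ vanishes on $Z\cup B^0$.

The derivatives of $\psi$ and of $\kappa\zeta\chi$ at the roots are orthogonal, because only the latter involve hub variables. The part $\kappa\zeta\chi$ contributes at most $2k\|\kappa\zeta\chi\|^2=o(k)$ to the terms indexed by $\mathcal M$. At the root of the $i$-th tower, $\partial_x\psi=\sqrt\theta\,\partial\psi/\partial u_i$. Hence, by \eqref{eq:poly} for $\mathcal M$, the terms indexed by $\mathcal M$ add up to at most $\ip{\psi}{L_k(\mathcal M)\psi}+O(\varepsilon k)$.

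Finally, since $\psi$ is balanced, $\sum_{x\in V^\pm}\partial_x\psi=\pm\frac12m_R\sqrt\theta\,g_R\chi=\pm\nu\kappa\chi$. For $h\in B^\pm$ we have $f(h)=\pm\kappa\chi$, so $h$ contributes $(\nu-\Lambda-2\nu)\kappa^2\|\chi\|^2$. The hubs therefore contribute at most
\[
-2\beta\nu\kappa^2\|\chi\|^2=-\frac{\beta\mu\theta}{4N}\|\chi\|^2=-\frac{\|\chi\|^2}{2N}+O(\varepsilon k).
\]

By Lemma \ref{lem:matching}, we conclude that $\ip{\phi}{(L_k(G)-k\Lambda I)\phi}\le-k/200+O(\varepsilon k)$. Fixing $\varepsilon$ small enough and using Step 3, we obtain
\[
\lk(G)\le k\Lambda-\frac k{400}\le\left(1-\frac1{400\Lambda}\right)k\lambda_2(G).
\]
Since $\Lambda=O(R^2/\varepsilon^2)$ and $R\le\log(n/k)$, the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alon}
G.~Alon.
\newblock Spectral comparison on Specht modules and mixing of the interchange process.
\newblock arXiv:2610.22151, 2026.

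\bibitem{AK}
G.~Alon and G.~Kozma.
\newblock Comparing with octopi.
\newblock {\em Ann. Inst. Henri Poincar\'e Probab. Stat.}, 56:2672--2685, 2020.

\bibitem{AKKSTV}
S.~Arora, S.~Khot, A.~Kolla, D.~Steurer, M.~Tulsiani, and N.~Vishnoi.
\newblock Unique games on expanding constraint graphs are easy.
\newblock In {\em Proceedings of STOC}, pages 21--28, 2008.

\bibitem{BSS}
J.~Batson, D.~A. Spielman, and N.~Srivastava.
\newblock Twice-Ramanujan sparsifiers.
\newblock {\em SIAM J. Comput.}, 41:1704--1721, 2012.

\bibitem{BH}
F.~G. S.~L. Brand\~ao and A.~W. Harrow.
\newblock Product-state approximations to quantum states.
\newblock {\em Comm. Math. Phys.}, 342:47--80, 2016.

\bibitem{CLR}
P.~Caputo, T.~Liggett, and T.~Richthammer.
\newblock Proof of Aldous' spectral gap conjecture.
\newblock {\em J. Amer. Math. Soc.}, 23:831--851, 2010.

\bibitem{CFKS}
H.~L. Cycon, R.~G. Froese, W.~Kirsch, and B.~Simon.
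\newblock {\em Schr\"odinger Operators}.
\newblock Springer, 1987.

\bibitem{Dalfo}
C.~Dalf\'o, F.~Duque, R.~Fabila-Monroy, M.~A. Fiol, C.~Huemer, A.~L. Trujillo-Negrete, and F.~J. Zaragoza Mart\'inez.
\newblock On the Laplacian spectra of token graphs.
\newblock {\em Linear Algebra Appl.}, 625:322--348, 2021.

\bibitem{DS}
P.~Diaconis and M.~Shahshahani.
\newblock Generating a random permutation with random transpositions.
\newblock {\em Z. Wahrsch. Verw. Gebiete}, 57:159--179, 1981.

\bibitem{FM}
R.~Fabila-Monroy, D.~Flores-Pe\~naloza, C.~Huemer, F.~Hurtado, J.~Urrutia, and D.~R. Wood.
\newblock Token graphs.
\newblock {\em Graphs Combin.}, 28:365--380, 2012.

\bibitem{Garland}
H.~Garland.
\newblock $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups.
\newblock {\em Ann. of Math.}, 97:375--423, 1973.

\bibitem{HKS}
J.~Hermon, G.~Kozma, and J.~Salez.
\newblock Universality of cutoff for the exclusion process.
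\newblock arXiv:2609.31187, 2026.

\bibitem{HS}
J.~Hermon and J.~Salez.
\newblock The interchange process on high-dimensional products.
\newblock {\em Ann. Appl. Probab.}, 31:84--98, 2021.

\bibitem{Lew}
A.~Lew.
\newblock Garland's method for token graphs.
\newblock arXiv:2305.02406, 2023.

\bibitem{Oliveira}
R.~I. Oliveira.
\newblock Mixing of the symmetric exclusion processes in terms of the corresponding single-particle random walk.
\newblock {\em Ann. Probab.}, 41:871--913, 2013.

\bibitem{Sagan}
B.~E. Sagan.
\newblock {\em The Symmetric Group}, second edition.
\newblock Springer, 2001.

\end{thebibliography}

\end{document}
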